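\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\RR}{\mathbb R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}

\title{Graph Laplacians without sampling error\\ and nonparametric regression on sparse geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gaussian neighbourhood graph of $N$ points on an unknown closed submanifold of dimension $d$. We prove that if the vertices are reweighted so that the degrees are equal, then the sampling error of the graph Laplacian vanishes to every order allowed by the smoothness of the manifold. Such weights exist, to the required precision, for every point cloud once the bandwidth exceeds the fill distance by a logarithmic factor, and they are computed from the kernel matrix alone. For independent points whose density is only bounded above and below, we obtain a graph of polylogarithmic degree whose Laplacian converges to the Laplace--Beltrami operator at the rate $N^{-2/d}$ up to logarithms, pointwise and spectrally in the uniform norm. We show that no graph Laplacian can improve this exponent. On smooth manifolds, extrapolation in the bandwidth gives any polynomial rate. Finally, one prior built on the eigenbasis of this sparse graph contracts at the exact minimax regression rate, in and out of sample, for every H\"older smoothness up to that of the manifold.
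\end{abstract}

\section{Introduction}

Laplacian eigenmaps \cite{BN} and diffusion maps \cite{CL} replace an unknown $d$-dimensional submanifold $\MM\subset\RR^D$ by a weighted graph on $N$ of its points. The graph Laplacian then stands in for the Laplace--Beltrami operator $\Delta$, and its eigenvectors serve as a basis for dimension reduction, clustering and regression.

The theory of these methods balances two errors. One is a bias of order $h^2$, where $h$ is the bandwidth. The other is a sampling error, governed by $(Nh^d)^{-1/2}$, which comes from replacing integrals by sums over neighbours. Because of the second, the best known rates need graphs of polynomially large degree. The sampling density must also be smooth, increasingly so as the functions to be estimated become smoother.

We show that the sampling error can be removed. Give each vertex $y$ a weight $q_y>0$, and let $\deg_q(x)=\sum_y k(x,y)q_y$, where $k$ is the Gaussian kernel of bandwidth $h$. In flat space,
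\begin{equation}\label{eq:idea}
h^{|a|}\,\partial^a\deg_q(x)=\sum_y H_a\Big(\frac{y-x}{h}\Big)k(x,y)q_y ,
\end{equation}
where the $H_a$ are the Hermite polynomials. So the degree function determines every local moment of the graph. It is also an entire function, so if it is nearly constant on the vertices then its derivatives nearly vanish. All the local moments then take their continuum values, wherever the points lie. We prove that this mechanism persists on curved manifolds of finite smoothness, and that positive weights equalizing the degrees exist.

\medskip\noindent\textbf{Related works:}

The classical pointwise rate for graph Laplacians is $N^{-2/(d+6)}$ \cite{Singer}. Up to logarithms, the spectral rate was improved from $N^{-1/(2d)}$ \cite{GGHS} to $N^{-1/(d+4)}$ \cite{CG}, also in the uniform norm \cite{CGL}, and then to $N^{-2/(d+4)}$, for eigenvalues in \cite{CW} and for eigenpairs in \cite{GLV}. Divol \cite{Divol} removed the logarithms from the last rate, which is to our knowledge the best available on general manifolds. For homogeneous Poisson points in a Euclidean domain, homogenization gives essentially $N^{-1/d}$ \cite{AV}. The eigenvalues of the usual normalized Laplacian have Gaussian fluctuations of order $N^{-1/2}$ \cite{BP}. Sinkhorn weights reduce the bias on the torus but leave a variance term \cite{WR}. Meshfree schemes such as \cite{LZ,HJP} can be accurate to high order, but they use estimated tangent spaces and weights of both signs, so they do not define a random walk.

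Regression in the graph eigenbasis was studied on manifolds in \cite{GBT} for smoothness at most $3$, and in \cite{SY} with a large number of unlabelled points. Our starting point is the work of Rosa and Rousseau \cite{RR}, who obtain minimax posterior contraction rates up to logarithms for every H\"older smoothness $\beta$. They need a design density of class $\CC^{\beta-1}$ and, at unlabelled points, $\beta>d/2$. With $n$ labels their graph has degree about $Nn^{-d/(2\beta+d)}$, and adaptation to $\beta$ uses a family of graphs. Their approximation bound contains the sampling term $h(\ln N/(Nh^d))^{1/2}$, which is the term we eliminate.

Several of our ingredients have antecedents. A vector that a similarity matrix maps to the constant $1$ is a weighting in Leinster's theory of magnitude \cite{Leinster}. Approximate partitions of unity by Gaussians times polynomials, at scattered Euclidean nodes, are constructed in \cite{LMS}. Quadrature weights that flatten a diffused measure appear in \cite{LS}. We obtain positive cubature from sampling inequalities by duality, as in \cite{MNW}. The analyticity of the Gaussian kernel is exploited in \cite{WR}. Expansions of the Gaussian \emph{integral} operator go back to \cite{CL}; see \cite{LSY} for high orders and combinations of bandwidths. We know of no earlier result showing that constant degrees force high order consistency of the \emph{graph}.

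\medskip\noindent\textbf{Our contributions:}

Our main result is deterministic. If the degrees are constant up to $\eta$, the transition operator of the graph has an expansion in powers of $h^2$ whose coefficients depend only on $\MM$. The points enter only through a term $h\eta\ln^2(1/h)$ (Theorem \ref{thm:rigid}). On a $\CC^\alpha$ manifold there are positive weights with $\eta\lesssim h^\alpha$, and a linear program finds them. On smooth manifolds it is enough to iterate the density normalization of \cite{CL} (Theorem \ref{thm:exist}).

We deduce expansions of the eigenvalues and spectral projectors (Theorem \ref{thm:spec}). For random points they give the rate $N^{-2/d}$ up to logarithms, and faster rates after extrapolation (Corollary \ref{cor:rates}). The exponent $2/d$ is optimal among all graph Laplacians (Theorem \ref{thm:lower}).

We then return to the regression problem of \cite{RR}. One graph of polylogarithmic degree gives adaptive minimax contraction, with no logarithmic loss, no smoothness of the design density and no condition $\beta>d/2$ (Theorem \ref{thm:post}).

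\medskip\noindent\textbf{Outline:} Section \ref{sec:model} defines the graph and the statistical model. Section \ref{sec:results} states the results and Section \ref{sec:proofs} contains the main proofs. The appendices treat local expansions, functional inequalities on the graph and posterior contraction.

\section{Model and notations}\label{sec:model}

For $s=i+t$ with $i\in\{0,1,\dots\}$ and $0<t\le1$, the space $\CC^s$ consists of the functions with bounded derivatives up to order $i$ whose derivatives of order $i$ are $t$-H\"older. Throughout, $\MM\subset\RR^D$ is a compact connected submanifold without boundary, of dimension $d\ge1$ and class $\CC^\alpha$, where $\alpha>2$ is not an integer. For $s\le\alpha$ we define $\CC^s(\MM)$ through a finite atlas. The nonnegative Laplace--Beltrami operator $\Delta$ has eigenvalues $0=\lambda_1<\lambda_2\le\cdots$ and eigenfunctions $\phi_j$, orthonormal for the normalized volume measure.

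Let $V=\{x_1,\dots,x_N\}\subset\MM$ have fill distance $\delta=\max_{x\in\MM}\min_{y\in V}|x-y|$. Let $h>0$ and $\ell=\ln(1/h)$.

\begin{assumption}\label{ass:h}
The bandwidth satisfies $\delta\le h\ell^{-3}$ and $h\le h_0$, where $h_0$ is a small constant.
\end{assumption}

The Gaussian kernel and its truncation are
\[
k(x,y)=k_0\,e^{-|x-y|^2/(2h^2)},\qquad k_0=(2\pi h^2)^{-d/2},\qquad \bar k(x,y)=k(x,y)\mathbf 1_{|x-y|\le h\ell}.
\]
For weights $q\in(0,\infty)^V$ we define the \emph{degree function} and the \emph{defect}
\[
\deg_q(x)=\sum_{y\in V}\bar k(x,y)q_y,\qquad \eta(q)=\max_{x\in V}|\deg_q(x)-1| .
\]
The transition operator and the graph Laplacian are
\[
Pf(x)=\frac1{\deg_q(x)}\sum_{y\in V}\bar k(x,y)q_yf(y),\qquad \LL=\frac2{h^2}(I-P).
\]
Thus $\LL$ is the random walk Laplacian for the symmetric edge weights $q_x\bar k(x,y)q_y$, and $\deg_q(x)$ is the total weight of the edges at $x$ per unit of vertex weight. The operator $\LL$ is self-adjoint for the probability measure $\nu_x=q_x\deg_q(x)/Z_q$ on $V$, where $Z_q$ is the normalizing constant. Its Dirichlet form is
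\[
\EE(f)=\inner{f|\LL f}_\nu=\frac1{Z_qh^2}\sum_{x,y\in V}q_x\bar k(x,y)q_y\,(f(x)-f(y))^2 .
\]
The factor $k_0$ can be absorbed into $q$ without changing $\LL$ or $\nu$, so the construction does not use $d$.

Let $(\hat\lambda_j,u_j)_{j\le N}$ be the eigenpairs of $\LL$, in increasing order and orthonormal in $L^2(\nu)$. The formula for $Pf(x)$ makes sense for all $x\in\MM$. When $\hat\lambda_j\le h^{-2}$ we extend $u_j$ to $\MM$ by $u_j=Pu_j/(1-h^2\hat\lambda_j/2)$. We write $\Sigma^J=\mathrm{span}(u_1,\dots,u_J)$.

In the statistical results we observe $x_1,\dots,x_N$ and $y_1,\dots,y_n$, for any $N\ge n$, where
\begin{equation}\label{eq:model}
x_i\overset{iid}{\sim}p_0,\qquad y_i=f_0(x_i)+\xi_i,\qquad \xi_i\overset{iid}{\sim}\mathcal N(0,\sigma^2).
\end{equation}
The noise is independent of the covariates and $\sigma$ is known. The density $p_0$ is only assumed to satisfy $0<p_-\le p_0\le p_+<\infty$. In this model we take
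\begin{equation}\label{eq:h}
h=\ln^5N\cdot\max_i\min_{j\ne i}|x_i-x_j| .
\end{equation}
Let $\mu_N$ be the empirical measure of the covariates and $r_N=(C\ln N/N)^{1/d}$, with $C$ large. With probability tending to $1$,
\begin{equation}\label{eq:good}
\mu_N(B(x,r))\asymp r^d\ \ (x\in\MM,\ r_N\le r\le1),\qquad N^{-1/d}\ln^{9/2}N\le h\lesssim N^{-1/d}\ln^6N .
\end{equation}
The first property follows from Chernoff's bound on a net, and it implies the upper bound on $h$. The lower bound follows from $\mathbb P(\min_{j>1}|x_1-x_j|\le t)\lesssim Nt^d$. On the event \eqref{eq:good} we have $\delta\le r_N$, so Assumption \ref{ass:h} holds for large $N$, and every vertex has $O(\ln^{7d}N)$ neighbours.

\medskip\noindent\textbf{Notations:} Balls are Euclidean. We write $\norm\cdot_\infty$ for the supremum over the whole of $\MM$, $\norm\cdot_\nu$ for the norm of $L^2(\nu)$, and $\norm f_n^2=n^{-1}\sum_{i\le n}f(x_i)^2$, and likewise $\norm f_N$. For a measure $\mu$ on $\MM$ let $K\mu(x)=\int k(x,y)\mu(dy)$. We identify weights $q$ with the measure having mass $q_y$ at $y$, and a function on $\MM$ with the measure having that density.

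The constants $c,C,h_0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, never depend on $V$, $h$, $q$ or $n$. They may depend on $\MM$, on smoothness indices, on a fixed eigenvalue under discussion, and on $p_\pm,\sigma,\norm{f_0}_{\CC^\beta}$. Remainders are uniform on $\MM$, and $O(h^\infty)$ means $O(h^A)$ for every $A$.

\section{Main results}\label{sec:results}

Assumption \ref{ass:h} is in force in all deterministic statements.

\subsection{Approximation results}

The first theorem says that the defect controls the whole sampling error.

\begin{theorem}\label{thm:rigid}
There are differential operators $B_0=I$, $B_1=-\Delta/2$, $B_2,\dots$, depending only on $\MM$, with $B_j:\CC^\beta(\MM)\to\CC^{\beta-2j}(\MM)$ bounded for $2j<\beta\le\alpha$, such that the following holds. For all weights $q$ with $\eta(q)\le1/\ell$, all $0<\beta\le\alpha$ and all $f\in\CC^\beta(\MM)$,
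\[
\Big\|Pf-\sum_{0\le2j<\beta}h^{2j}B_jf\Big\|_\infty\lesssim\big(h^\beta+h\ell^2\eta(q)\big)\norm f_{\CC^\beta}.
\]
\end{theorem}

The proof is in Section \ref{sec:pr:rigid}. The points are arbitrary and $\eta(q)$ is computable, so the bound applies to the output of any algorithm. The next theorem shows that the defect can be made negligible.

\begin{theorem}\label{thm:exist}
\begin{enumerate}
\item There are a constant $C_0$ and weights $q\in(0,\infty)^V$ with $\eta(q)\le C_0h^\alpha$.
\item Let $q^0\equiv1$ and $q^{t+1}_x=q^t_x/\deg_{q^t}(x)$. Then for every $T\ge1$,
\[
\min_{1\le t\le T}\eta(q^t)\lesssim h^{-d/2}\Big(h^\alpha+\frac{\ln N}T\Big)^{1/2}.
\]
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:pr:exist}. We call $q\in(0,\infty)^V$ \emph{balanced} if $\eta(q)\le2C_0h^\alpha$. For balanced weights the bound in Theorem \ref{thm:rigid} is simply $O(h^\beta\norm f_{\CC^\beta})$.

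Balanced weights can be computed without knowing $\alpha$ or $C_0$. Minimize $\eta$ over $[0,\infty)^V$, which is a linear program, and add $e^{-\ell^2}/(Nk_0)$ to each coordinate. We use these weights in model \eqref{eq:model}, selecting them and the eigenvectors as measurable functions of the unordered set $V$.

\begin{remark}
The first iterate $q^1$ is the density normalization of Coifman and Lafon \cite{CL}. If $\MM$ is of class $\CC^{\alpha'}$ with $\alpha'>2\alpha+d$, part 2 applied with $\alpha'$ shows that one of the first $\lceil h^{-\alpha'}\ln N\rceil$ iterates is balanced. On a smooth manifold, therefore, it suffices to repeat the usual normalization and keep the iterate with the smallest defect.
\end{remark}

\subsection{Spectral convergence rates}

Fix an eigenvalue $\lambda$ of $\Delta$, of any multiplicity, and let $\II=\{j:\lambda_j=\lambda\}$. Set
\[
\hat\Lambda_h=\frac1{|\II|}\sum_{j\in\II}\hat\lambda_j,\qquad \hat E_h(x,y)=\sum_{j\in\II}u_j(x)u_j(y),\qquad E(x,y)=\sum_{j\in\II}\phi_j(x)\phi_j(y).
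\]

\begin{theorem}\label{thm:spec}
There are numbers $\Lambda_i$ and bounded functions $E_i$, depending only on $\MM$ and $\lambda$, such that for all balanced weights
\[
\hat\Lambda_h=\lambda+\sum_{0<2i<\alpha-2}h^{2i}\Lambda_i+O(h^{\alpha-2}),\qquad
\hat E_h=E+\sum_{0<2i<\alpha-2}h^{2i}E_i+O(h^{\alpha-2}),
\]
uniformly on $\MM\times\MM$. Moreover, the orthonormal basis $(\phi_j)_{j\in\II}$ of the eigenspace can be chosen so that
\[
|\hat\lambda_j-\lambda_j|+\norm{u_j-\phi_j}_\infty\lesssim h^{\min(2,\alpha-2)},\qquad j\in\II .
\]
\end{theorem}

The proof is in Section \ref{sec:pr:spec}. The coefficients do not depend on the points, so Richardson extrapolation cancels them. Let $b=\lceil\alpha/2\rceil-1$, and let $c_0,\dots,c_{b-1}$ solve the Vandermonde system $\sum_tc_t4^{ti}=\mathbf 1_{i=0}$, $0\le i<b$. Theorems \ref{thm:rigid} and \ref{thm:spec} together with \eqref{eq:good} give the following.

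\begin{corollary}\label{cor:rates}
In model \eqref{eq:model} with the bandwidth \eqref{eq:h}, the following hold with probability tending to $1$.
\begin{enumerate}
\item If $\alpha>4$, then for each fixed $j$ and a suitable choice of eigenbasis,
\[
\sup_{\norm f_{\CC^4}\le1}\norm{\LL f-\Delta f}_\infty+|\hat\lambda_j-\lambda_j|+\norm{u_j-\phi_j}_\infty\lesssim N^{-2/d}\ln^{12}N .
\]
\item With balanced weights at each of the bandwidths $h,2h,\dots,2^{b-1}h$,
\[
\Big|\sum_tc_t\hat\Lambda_{2^th}-\lambda\Big|+\sup_{\MM\times\MM}\Big|\sum_tc_t\hat E_{2^th}-E\Big|\lesssim\big(N^{-1/d}\ln^6N\big)^{\alpha-2}.
\]
\end{enumerate}
\end{corollary}

The first rate is faster than $N^{-1/2}$ when $d\le3$. The second is as fast as any prescribed power of $N$ when $\MM$ is $\CC^\infty$. There is no conflict with the lower bound $N^{-2/(d+4)}$ of \cite{GLV}, which concerns an operator that depends on the unknown density.

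We now show that the first rate is optimal. A \emph{graph Laplacian on $V$} is any operator
\[
Lf(x)=\frac1{\nu_x}\sum_{y\in V}w_{xy}(f(x)-f(y)),
\]
where $w_{xy}=w_{yx}\ge0$ and $\nu$ is a positive probability vector. This covers the unnormalized, random walk, nearest neighbour and bistochastic constructions. The weights may even use knowledge of $\MM$.

\begin{theorem}\label{thm:lower}
Let $x_1,\dots,x_N$ be independent and uniform on the flat torus $\MM=\{x\in\mathbb C^d:|x^1|=\dots=|x^d|=1\}$. There is $c>0$ such that, with probability tending to $1$, the following holds for every graph Laplacian $L$ on $V$ and every $\epsilon>0$. Suppose that either
\begin{enumerate}
\item $\max_V|Lf-\Delta f|\le\epsilon\norm f_{\CC^4}$ for all $f\in\CC^4(\MM)$, or
\item for some orthonormal eigenbasis $(\phi_j)$ and each $j$ with $\lambda_j\le4$, the operator $L$ has an eigenpair $(\hat\lambda,u)$ with $|\hat\lambda-\lambda_j|+\max_V|u-\phi_j|\le\epsilon$.
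\end{enumerate}
Then $\epsilon\ge cN^{-2/d}/\ln N$.
\end{theorem}

The proof is in Section \ref{sec:pr:lower}. The result is an analogue, for random points and for spectra, of the classical second order barrier for monotone difference schemes.

\subsection{Prior and posterior contraction rates}

Let $J_{\max}=\#\{j:\hat\lambda_j\le h^{-2}\}$. The prior $\Pi$ is the law of
\begin{equation}\label{eq:prior}
f=\sum_{j=1}^Jj^{-1/2-\tau}Z_ju_j,\qquad Z_j\overset{iid}{\sim}\mathcal N(0,1),\quad\tau\sim\mathrm{Exp}(1),\quad\Pi(J)\propto2^{-J}\ \ (1\le J\le J_{\max}),
\end{equation}
where $J$, $\tau$ and the $Z_j$ are independent. It uses one graph and does not depend on $\beta$, $d$ or $n$.

\begin{theorem}\label{thm:post}
In model \eqref{eq:model} with the bandwidth \eqref{eq:h}, let $f_0\in\CC^\beta(\MM)$ with $0<\beta\le\alpha$. There is $C>0$ such that, for any sequence $N=N_n\ge n$,
\[
\Pi\Big[\norm{f-f_0}_n+\norm{f-f_0}_N+\norm{f-f_0}_{L^2(\MM)}>Cn^{-\frac\beta{2\beta+d}}\,\Big|\,x_{1:N},y_{1:n}\Big]\longrightarrow0
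\]
in probability as $n\to\infty$.
\end{theorem}

The proof is in Appendix \ref{app:post}. The rate is the classical minimax rate \cite{Stone}, and the Bayesian part of the argument is standard \cite{GV}. The new input is that the eigenvectors of one sparse graph approximate $\CC^\beta$ functions at the optimal order $J^{-\beta/d}$, for all $\beta\le\alpha$ at once and however rough $p_0$ is (Lemma \ref{lem:basis}).

\begin{remark}
The proofs use the Gaussian kernel, the absence of a boundary, and the fact that the covariates lie exactly on $\MM$. The powers of the logarithm have not been optimized. We do not claim that the exponent $\alpha-2$ in Corollary \ref{cor:rates} is optimal, nor a running time for the weights that is better than polynomial.
\end{remark}

\section{Main proofs}\label{sec:proofs}

We begin with three lemmas, which are proved in Appendix \ref{app:local}.

By compactness there is $r_0>0$ such that near each $x$ the manifold is a graph over $T_x\MM\simeq\RR^d$:
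\[
\Phi_x(u)=x+u+g_x(u),\qquad |u|<r_0,\qquad g_x(u)\perp T_x\MM .
\]
Here $g_x(0)=0$, $dg_x(0)=0$ and $\norm{g_x}_{\CC^\alpha}\lesssim1$. The map $\Phi_x$ is $2$-Lipschitz and its image contains $\MM\cap B(x,r_0/2)$.

\begin{lemma}\label{lem:chart}
There is an integer $s_0$ with the following property. For all $x$ and $h$ there is a polynomial $R$ on $\RR^d\times\RR^d$, of degree at most $s_0$ and with coefficients $O(1)$, such that for $|v|,|w|<r_0/h$,
\[
k(\Phi_x(hw),\Phi_x(hv))=k_0e^{-|v-w|^2/2}\Big[1+h^2R(v,w)+O\big(h^\alpha(1+|v|+|w|)^{s_0}\big)\Big].
\]
\end{lemma}

\begin{lemma}\label{lem:cont}
There are differential operators $A_j$, bounded from $\CC^s(\MM)$ to $\CC^{s-2j}(\MM)$ for $2j<s\le\alpha$, such that for $0<s\le\alpha$,
\[
Kf=\sum_{0\le2j<s}h^{2j}A_jf+O(h^s\norm f_{\CC^s}).
\]
Moreover $A_0=I$ and $A_1f=-\frac12\Delta f+(A_11)f$.
\end{lemma}

Let $Q=[-1,1]^d$, $m=\lceil\ell\rceil$ and $V_x=\{v\in Q:\Phi_x(hv)\in V\}$. For $v\in Q$, let $\pi(v)$ be a nearest point of $V_x$.

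\begin{lemma}\label{lem:poly}
\begin{enumerate}
\item If $F$ is entire on $\mathbb C^d$ and $|F(w)|\le e^{|w|^2}$, then its Taylor polynomial $F_m$ of degree $m$ at $0$ satisfies $\sup_Q|F-F_m|=O(h^\infty)$.
\item For $r\in\{1,\infty\}$ and every polynomial $p$ of degree at most $m$,
\[
\norm{\partial^ap}_{L^r(Q)}\le(C\ell^2)^{|a|}\norm p_{L^r(Q)},\qquad\norm{p-p\circ\pi}_{L^r(Q)}\lesssim\ell^{-1}\norm p_{L^r(Q)}.
\]
\end{enumerate}
\end{lemma}

Expansions like that of Lemma \ref{lem:cont} can be inverted. Suppose a linear operator $\mathcal T$ has such an expansion for all $s\le\alpha$, with coefficients $T_0=I,T_1,\dots$. For $f\in\CC^\beta$ set $f^{[0]}=f$ and $f^{[j]}=-\sum_{i=1}^jT_if^{[j-i]}$. Expanding $\mathcal Tf^{[j]}$ to order $\beta-2j$ gives
\begin{equation}\label{eq:invert}
f^\sharp:=\sum_{0\le2j<\beta}h^{2j}f^{[j]},\qquad\norm{f^{[j]}}_{\CC^{\beta-2j}}\lesssim\norm f_{\CC^\beta},\qquad\mathcal Tf^\sharp=f+O(h^\beta\norm f_{\CC^\beta}).
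\end{equation}
Taking $\mathcal T=K$, $f=1$ and $\beta=\alpha$, we obtain a positive function $\omega=\sum_{2j<\alpha}h^{2j}\omega_j=1+O(h^2)$. It is the continuum counterpart of balanced weights. Define $B_jf=\sum_{i=0}^jA_i(\omega_{j-i}f)$. Then $B_0=I$, $B_1=-\Delta/2$, and by Lemma \ref{lem:cont},
\begin{equation}\label{eq:omega}
K\omega=1+O(h^\alpha),\qquad K(\omega f)=\sum_{0\le2j<\beta}h^{2j}B_jf+O(h^\beta\norm f_{\CC^\beta}).
\end{equation}

Finally, let $\mu$ be a positive measure on $\MM$ with $\mu(B(z,h))\lesssim h^d$ for all $z\in\MM$. Then $\mu(B(\zeta,r))\lesssim r^d$ for all $\zeta\in\RR^D$ and $r\ge h$. Summing over shells gives
\begin{equation}\label{eq:tail}
\int e^{-|y-\zeta|^2/(4h^2)}\mu(dy)\lesssim h^d,\qquad\zeta\in\RR^D .
\end{equation}
We also use throughout that $0\le k-\bar k\le k_0e^{-\ell^2/2}=O(h^\infty)$.

\subsection{Proof of Theorem \ref{thm:rigid}}\label{sec:pr:rigid}

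Write $\epsilon=\eta(q)+h^\alpha$ and $\mu=q-\omega$.

\emph{Step 1: local mass.} If $B(z,h)$ contains a vertex $y$, then $2\ge\deg_q(y)\ge e^{-2}k_0\,q(B(z,h))$. Hence $|\mu|(B(z,h))\lesssim h^d$ for all $z\in\MM$. In particular $Kq=\deg_q+O(h^\infty)$, and \eqref{eq:omega} gives
\begin{equation}\label{eq:onV}
|K\mu|\lesssim\epsilon\quad\text{on }V .
\end{equation}
Fix $x\in\MM$. Restrict $h^{-d}\mu$ to the range of $\Phi_x$, and let $\tilde\mu$ be its image under $y\mapsto\Phi_x^{-1}(y)/h$. Every unit ball of $\RR^d$ has $|\tilde\mu|$-mass $O(1)$.

\emph{Step 2: from values to derivatives.} With $R$ as in Lemma \ref{lem:chart}, define
\[
F(w)=\int e^{-\sum_i(v_i-w_i)^2/2}\big(1+h^2R(v,w)\big)\,\tilde\mu(dv),\qquad w\in\mathbb C^d .
\]
This function is entire, and $|F(w)|\lesssim(1+|w|)^{s_0}e^{|\operatorname{Im}w|^2/2}\lesssim e^{|w|^2}$. For $w\in Q$, Lemma \ref{lem:chart} gives
\[
F(w)=(2\pi)^{d/2}K\mu(\Phi_x(hw))+O(h^\alpha),
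\]
because the part of $\MM$ outside the chart contributes $O(h^\infty)$. So $|F|\lesssim\epsilon$ on $V_x$, by \eqref{eq:onV}. Lemma \ref{lem:poly} now yields
\[
\sup_Q|F_m|\le C\epsilon+C\ell^{-1}\sup_Q|F_m|,
\]
and therefore $\sup_Q|F_m|\lesssim\epsilon$. Using Lemma \ref{lem:poly} again, for each fixed multi-index $a$,
\begin{equation}\label{eq:der}
|\partial^aF(0)|=|\partial^aF_m(0)|\lesssim\ell^{2|a|}\epsilon .
\end{equation}
Since $x$ is arbitrary, the case $a=0$ extends \eqref{eq:onV} to the whole manifold:
\begin{equation}\label{eq:onM}
\norm{K\mu}_\infty+\norm{\deg_q-1}_\infty\lesssim\epsilon .
\end{equation}

\emph{Step 3: from derivatives to moments.} Let
\[
M_j=\max_{|a|\le j}\Big|\int v^ae^{-|v|^2/2}\tilde\mu(dv)\Big| .
\]
By Step 1, $M_j\lesssim1$ for each fixed $j$. Differentiating under the integral gives the curved form of \eqref{eq:idea}:
\[
\partial^aF(0)=\int\big(H_a(v)+h^2R_a(v)\big)e^{-|v|^2/2}\tilde\mu(dv),
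\]
where $R_a$ is a polynomial of degree at most $|a|+s_0$ with coefficients $O(1)$. The $H_a$ with $|a|\le j$ span the polynomials of degree at most $j$. Hence \eqref{eq:der} implies
\[
M_j\lesssim\ell^{2j}\epsilon+h^2M_{j+s_0}.
\]
Apply this inequality $t=\lceil\alpha/2\rceil$ times, and bound the last moment by a constant. Since $h^2\ell^{2s_0}\lesssim1$ and $h^{2t}\le\epsilon$,
\begin{equation}\label{eq:mom}
M_j\lesssim\sum_{i<t}h^{2i}\ell^{2(j+is_0)}\epsilon+h^{2t}\lesssim\ell^{2j}\epsilon .
\end{equation}

\emph{Step 4: conclusion.} Let $\norm f_{\CC^\beta}\le1$. By Taylor's formula,
\[
f(\Phi_x(hv))-f(x)=\sum_{1\le|a|<\beta}h^{|a|}f_av^a+O(h^\beta|v|^\beta),\qquad|f_a|\lesssim1 .
\]
Lemma \ref{lem:chart} with $w=0$ and \eqref{eq:mom} then give
\[
\Big|\int k(x,y)(f(y)-f(x))\mu(dy)\Big|\lesssim h^\beta+\sum_{1\le j<\beta}h^j(M_j+h^2M_{j+s_0})\lesssim h^\beta+h\ell^2\epsilon .
\]
Combining this with \eqref{eq:omega},
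\[
\deg_q(x)\,\big(Pf(x)-f(x)\big)=\sum_{0<2j<\beta}h^{2j}B_jf(x)+O(h^\beta+h\ell^2\epsilon).
\]
By \eqref{eq:onM}, dividing by $\deg_q(x)$ changes the sum by $O(h^2\epsilon)$. As $h^{1+\alpha}\ell^2\lesssim h^\beta$, the theorem follows. \qed

\medskip
We record one consequence. If $q$ is balanced and $0<\beta\le\alpha$, then
\begin{equation}\label{eq:quad}
\int f\,d\nu=\frac{\int_\MM f\omega}{\int_\MM\omega}+O(h^\beta\norm f_{\CC^\beta}).
\end{equation}
Indeed, let $\norm f_{\CC^\beta}\le1$ and apply \eqref{eq:invert} with $\mathcal T=K$. By the symmetry of $k$ and \eqref{eq:onM}, $\int f\,d\mu=\int_\MM f^\sharp K\mu+O(h^\beta)=O(h^\beta)$. It remains to note that $Z_q\nu_x=(1+O(h^\alpha))q_x$, and to take $f=1$ to evaluate $Z_q$.

\subsection{Proof of Theorem \ref{thm:exist}}\label{sec:pr:exist}

\emph{Part 1.} Let $\mathcal Z$ be a maximal $h$-separated subset of $\MM$, and let $Q_z=\Phi_z(hQ)$ for $z\in\mathcal Z$. Since $\MM\cap B(z,h)\subset Q_z\subset B(z,Ch)$, these sets cover $\MM$ with bounded overlap. Write
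\[
\omega=\sum_{z}\omega^z,\qquad\omega^z=\frac{\mathbf 1_{Q_z}}{\sum_{z'}\mathbf 1_{Q_{z'}}}\,\omega .
\]
In the coordinate $v\in Q$, the measure $\omega^z$ is $h^d\rho_z(v)\,dv$ with $\rho_z\asymp1$.

Let $p$ be a polynomial of degree at most $m$ that is nonnegative on $V_z$. Its negative part is at most $|p-p\circ\pi|$. So by Lemma \ref{lem:poly},
\[
\int_Qp\rho_z\ge\int_Q|p|\rho_z-2\int_Q|p-p\circ\pi|\rho_z\ge(c-C/\ell)\norm p_{L^1(Q)}\ge0 .
\]
By Farkas' lemma, the functional $p\mapsto\int_Qp\rho_z$ is a nonnegative combination of evaluations at points of $V_z$. In other words, there is a nonnegative measure $q^z$ on $V\cap Q_z$ with the same moments as $\omega^z$ up to degree $m$ in the coordinate $v$. In particular it has mass $O(h^d)$.

Fix $x\in\MM$. If $|x-z|>h\ell$, then $K(q^z-\omega^z)(x)=O(h^\infty)$. Otherwise $x=\Phi_z(hw)$ with $|x-z|/(2h)\le|w|\le\ell$. The function $v\mapsto e^{-|v-w|^2/2}(1+h^2R(v,w))$ extends to an entire function bounded by $C\ell^{s_0}e^{|v|^2}$. By Lemma \ref{lem:poly} it is within $O(h^\infty)$ on $Q$ of a polynomial of degree at most $m$, whose integral against $q^z-\omega^z$ vanishes. Only the remainder in Lemma \ref{lem:chart} is left, so
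\[
|K(q^z-\omega^z)(x)|\lesssim h^\alpha(1+|w|)^{s_0}e^{-|w|^2/4}+O(h^\infty).
\]
There are $O(h^{-d})$ points in $\mathcal Z$ and they are $h$-separated, so these bounds sum to $O(h^\alpha)$. Thus $q=\sum_zq^z$ satisfies $\deg_q=K\omega+O(h^\alpha)=1+O(h^\alpha)$. Adding $h^\alpha/(Nk_0)$ to each coordinate makes the weights positive.

\emph{Part 2.} We use an entropy as a Lyapunov function, as is usual for multiplicative iterations \cite{Egg}. Let $q^*$ be the weights from part 1, and write $[q,q']=\sum_{x,y}q_x\bar k(x,y)q'_y$.

For $t\ge1$ we have $q^t_x\le1/k_0$. Also $q^t(B(z,h))\le e^2/k_0$, because $\deg_{q^{t-1}}\ge e^{-2}k_0\,q^{t-1}(B(z,h))$ on $B(z,h)$. Hence $q^t(V)\lesssim1$. We also have $q^*(V)\lesssim1$. By the inequality $2ab\le a^2+b^2$ and symmetry,
\[
[q^t,q^t]\le\sum_{x,y}\frac{q^{t-1}_x\bar k(x,y)q^{t-1}_y}{\deg_{q^{t-1}}(x)^2}=q^t(V).
\]
Since $[q,q^*]=(1+O(h^\alpha))q(V)$ for all nonnegative $q$, it follows that
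\[
e_t:=[q^t-q^*,q^t-q^*]\le q^*(V)-q^t(V)+Ch^\alpha .
\]
Using $\ln s\le s-1$,
\[
\sum_xq^*_x\ln\frac{q^t_x}{q^{t+1}_x}=\sum_xq^*_x\ln\deg_{q^t}(x)\le[q^*,q^t]-q^*(V)\le-e_t+Ch^\alpha .
\]
Sum over $1\le t\le T$. As $q^1_x\ge1/(Nk_0)$, we have $q^{T+1}_x/q^1_x\le N$. Therefore $\min_{t\le T}e_t\lesssim h^\alpha+T^{-1}\ln N$. The kernel $k$ is positive semidefinite, so the Cauchy--Schwarz inequality gives $|K(q^t-q^*)(x)|^2\le k_0(e_t+O(h^\infty))$. The claim follows. \qed

\subsection{Proof of Theorem \ref{thm:spec}}\label{sec:pr:spec}

Let $\Gamma$ be a circle in $\mathbb C$, centred at $\lambda$, that separates $\lambda$ from the rest of the spectrum of $\Delta$. By Lemma \ref{lem:eig}, for small $h$ it encloses exactly the $\hat\lambda_j$ with $j\in\II$, and it stays at distance at least $c$ from all the $\hat\lambda_j$.

\emph{Stability.} Let $z\in\Gamma$ and let $f$ be bounded on $\MM$. The equation $(\LL-z)w=f$ reads
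\[
\rho w=Pw+\tfrac12h^2f,\qquad\rho=1-\tfrac12h^2z .
\]
It has a unique solution on $V$, with $\norm w_\nu\lesssim\norm f_\nu$, and this determines $w$ on $\MM$. Iterate the equation $t=\lceil h^{-2}\rceil$ times:
\[
w=\rho^{-t}P^tw+\frac{h^2}2\sum_{i<t}\rho^{-i-1}P^if .
\]
The powers of $\rho$ are bounded and $P$ is a contraction in the uniform norm. Lemma \ref{lem:ultra} gives $\norm{P^tw}_\infty\lesssim\norm w_\nu$. Hence
\begin{equation}\label{eq:stab}
\norm{(\LL-z)^{-1}f}_\infty\lesssim\norm f_\infty,\qquad z\in\Gamma .
\end{equation}

\emph{Expansion of the resolvent.} In charts the coefficients of $\Delta$ are of class $\CC^{\alpha-2}$. By Schauder theory \cite[Chapter 6]{GT}, the eigenfunctions belong to $\CC^\alpha$, and $(\Delta-z)^{-1}:\CC^{s-2}\to\CC^s$ is bounded, uniformly on $\Gamma$, for each non-integer $s\in(2,\alpha]$. Put $\Delta_i=-2B_{i+1}$, so that $\Delta_0=\Delta$. For $a\in\II$ and $0<2j<\alpha-2$ define
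\[
w_0=\frac{\phi_a}{\lambda-z},\qquad w_j=-(\Delta-z)^{-1}\sum_{i=1}^j\Delta_iw_{j-i}.
\]
By induction, $w_j$ is bounded in $\CC^{\alpha-2j}$. Apply Theorem \ref{thm:rigid} to $w_j$ with $\beta=\alpha-2j$ and collect the powers of $h$. This gives $(\LL-z)\sum_jh^{2j}w_j=\phi_a+O(h^{\alpha-2})$. By \eqref{eq:stab},
\begin{equation}\label{eq:res}
(\LL-z)^{-1}\phi_a=\sum_{0\le2j<\alpha-2}h^{2j}w_j+O(h^{\alpha-2}).
\end{equation}

\emph{Conclusion.} Call a quantity \emph{expandable} if, up to $O(h^{\alpha-2})$, it is a polynomial in $h^2$ with bounded coefficients that depend only on $\MM$ and $(\phi_a)_{a\in\II}$. Sums and products of expandable quantities are expandable. So is the inverse of an expandable matrix whose leading coefficient is invertible.

Integrate \eqref{eq:res} over $\Gamma$ against $-dz/(2\pi i)$ and against $-z\,dz/(2\pi i)$. We find that
\[
U_a=\sum_{j\in\II}\inner{\phi_a|u_j}_\nu u_j\qquad\text{and}\qquad\LL U_a
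\]
are expandable, with leading terms $\phi_a$ and $\lambda\phi_a$. In both, the coefficient of $h^{2j}$ lies in $\CC^{\alpha-2j}$. So by \eqref{eq:quad} the matrices
\[
G_{aa'}=\inner{U_a|U_{a'}}_\nu=\inner{U_a|\phi_{a'}}_\nu,\qquad S_{aa'}=\inner{\LL U_a|U_{a'}}_\nu=\inner{\LL U_a|\phi_{a'}}_\nu
\]
are expandable, with leading terms $I$ and $\lambda I$. In particular $U=(U_a)_{a\in\II}$ is a basis of $\mathrm{span}(u_j:j\in\II)$. Therefore
\[
\hat\Lambda_h=|\II|^{-1}\operatorname{tr}(G^{-1}S),\qquad\hat E_h(x,y)=U(x)^TG^{-1}U(y),
\]
and both are expandable, with leading terms $\lambda$ and $E$.

Let $\kappa=\min(2,\alpha-2)$. The $\hat\lambda_j$ with $j\in\II$ are the eigenvalues of the symmetric matrix $G^{-1/2}SG^{-1/2}=\lambda I+O(h^\kappa)$. Also $(u_j)_{j\in\II}=\mathsf OG^{-1/2}U$ for some orthogonal matrix $\mathsf O$, and this is within $O(h^\kappa)$ of $\mathsf O(\phi_a)_{a\in\II}$. \qed

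\subsection{Proof of Theorem \ref{thm:lower}}\label{sec:pr:lower}

Let $r=c_1N^{-1/d}$, where $c_1$ is so small that every ball of radius $r$ has probability at most $1/(eN)$. Join two points when their distance is at most $r$. The expected number of self-avoiding paths with $t$ steps is at most $Ne^{-t}$. Taking $t=\lceil2\ln N\rceil$, we see that with probability tending to $1$ every component has diameter at most $3r\ln N$. We work on this event. Choose one point in each component, and let $\psi(x)$ be the point chosen in the component of $x$.

We may assume that $\epsilon\le N^{-2/d}$. The coordinate $x^i$ and its square are eigenfunctions of $\Delta$, with eigenvalues $1$ and $4$. Under either hypothesis there are therefore functions $U^i,W^i:V\to\mathbb C$ such that, uniformly on $V$,
\[
U^i=x^i+O(\epsilon),\quad LU^i=x^i+O(\epsilon),\quad W^i=(x^i)^2+O(\epsilon),\quad LW^i=4(x^i)^2+O(\epsilon).
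\]
Let $\EE_L(f,g)=\inner{Lf|g}_\nu$ be the Hermitian Dirichlet form of $L$, and write $\EE_L(f)=\EE_L(f,f)$. Then $\EE_L(U^i)=1+O(\epsilon)$. Since the form is nonnegative,
\[
\EE_L\big((U^i)^2\big)\ge2\operatorname{Re}\EE_L\big(W^i,(U^i)^2\big)-\EE_L(W^i)=4+O(\epsilon).
\]
On the other hand, put $e_{xy}=|U^i_x-U^i_y|^2$. By the parallelogram law,
\[
|(U^i_x)^2-(U^i_y)^2|^2=e_{xy}\big(2|U^i_x|^2+2|U^i_y|^2-e_{xy}\big)=e_{xy}\big(4+O(\epsilon)-e_{xy}\big).
\]
Summing over the edges gives $\EE_L((U^i)^2)=4+O(\epsilon)-\sum_{\{x,y\}}w_{xy}e_{xy}^2$. We compare the two estimates and sum over $i$. With $U=(U^1,\dots,U^d)$, we obtain
\begin{equation}\label{eq:fourth}
\sum_{\{x,y\}}w_{xy}|U_x-U_y|^4\lesssim\epsilon .
\end{equation}
If $\psi(x)\ne\psi(y)$, then $|x-y|>r$. For such pairs $|U_x-U_y|\ge|x-y|/2\ge r/2$, and $|\psi(x)-\psi(y)|\lesssim|U_x-U_y|\ln N$. Since $\psi(x)=x+o(1)$, it follows from \eqref{eq:fourth} that
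\[
d+o(1)=\Big|\sum_i\inner{LU^i|\psi^i}_\nu\Big|\le\sum_{\{x,y\}}w_{xy}|U_x-U_y|\,|\psi(x)-\psi(y)|\lesssim\frac{\epsilon\ln N}{r^2}.
\]
This is the claimed bound. \qed

\begin{thebibliography}{99}\small
\bibitem{AV} S. Armstrong and R. Venkatraman. Optimal convergence rates for the spectrum of the graph Laplacian on Poisson point clouds. Preprint, 2023.
\bibitem{BP} E. Bae and W. Polonik. First-order asymptotic expansions for spectral convergence of normalized graph Laplacians constructed from samples on manifolds. arXiv:2611.13623, 2026.
\bibitem{BN} M. Belkin and P. Niyogi. Laplacian eigenmaps for dimensionality reduction and data representation. \emph{Neural Comput.}, 15, 2003.
\bibitem{CG} J. Calder and N. Garc\'ia Trillos. Improved spectral convergence rates for graph Laplacians on $\varepsilon$-graphs and $k$-NN graphs. \emph{Appl. Comput. Harmon. Anal.}, 60, 2022.
\bibitem{CGL} J. Calder, N. Garc\'ia Trillos and M. Lewicka. Lipschitz regularity of graph Laplacians on random data clouds. \emph{SIAM J. Math. Anal.}, 54, 2022.
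\bibitem{CW} X. Cheng and N. Wu. Eigen-convergence of Gaussian kernelized graph Laplacian by manifold heat interpolation. \emph{Appl. Comput. Harmon. Anal.}, 61, 2022.
\bibitem{CL} R. Coifman and S. Lafon. Diffusion maps. \emph{Appl. Comput. Harmon. Anal.}, 21, 2006.
\bibitem{Divol} V. Divol. Spectral stability of empirical metric-measure Laplacians. arXiv:2608.23150, 2026.
\bibitem{Egg} P. Eggermont. Multiplicative iterative algorithms for convex programming. \emph{Linear Algebra Appl.}, 130, 1990.
\bibitem{GGHS} N. Garc\'ia Trillos, M. Gerlach, M. Hein and D. Slep\v cev. Error estimates for spectral convergence of the graph Laplacian on random geometric graphs toward the Laplace--Beltrami operator. \emph{Found. Comput. Math.}, 20, 2020.
\bibitem{GLV} N. Garc\'ia Trillos, C. Li and R. Venkatraman. Minimax rates for the estimation of eigenpairs of weighted Laplace--Beltrami operators on manifolds. arXiv:2506.00171, 2025.
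\bibitem{GV} S. Ghosal and A. van der Vaart. \emph{Fundamentals of Nonparametric Bayesian Inference}. Cambridge University Press, 2017.
\bibitem{GT} D. Gilbarg and N. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\bibitem{GBT} A. Green, S. Balakrishnan and R. Tibshirani. Minimax optimal regression over Sobolev spaces via Laplacian eigenmaps on neighbourhood graphs. \emph{Inf. Inference}, 12, 2023.
\bibitem{HJP} J. Harlim, S. W. Jiang and J. W. Peoples. Radial basis approximation of tensor fields on manifolds: from operator estimation to manifold learning. arXiv:2208.08369, 2022.
\bibitem{HST} E. Hille, G. Szeg\H o and J. Tamarkin. On some generalizations of a theorem of A. Markoff. \emph{Duke Math. J.}, 3, 1937.
\bibitem{LMS} F. Lanzara, V. Maz'ya and G. Schmidt. Approximate approximations from scattered data. \emph{J. Approx. Theory}, 145, 2007.
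\bibitem{LSY} G. Lei, L. Shi and X. Yuan. High-order Gaussian approximation of Besov functions on manifolds. arXiv:2610.27022, 2026.
\bibitem{Leinster} T. Leinster. The magnitude of metric spaces. \emph{Doc. Math.}, 18, 2013.
\bibitem{LZ} J. Liang and H. Zhao. Solving partial differential equations on point clouds. \emph{SIAM J. Sci. Comput.}, 35, 2013.
\bibitem{LS} G. Linderman and S. Steinerberger. Numerical integration on graphs: where to sample and how to weigh. \emph{Math. Comp.}, 89, 2020.
\bibitem{MNW} H. Mhaskar, F. Narcowich and J. Ward. Spherical Marcinkiewicz--Zygmund inequalities and positive quadrature. \emph{Math. Comp.}, 70, 2001.
\bibitem{RR} P. Rosa and J. Rousseau. Nonparametric regression on random geometric graphs sampled from submanifolds. arXiv preprint, 2024.
\bibitem{SC} L. Saloff-Coste. \emph{Aspects of Sobolev-Type Inequalities}. Cambridge University Press, 2002.
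\bibitem{SY} D. Sanz-Alonso and R. Yang. Unlabeled data help in graph-based semi-supervised learning: a Bayesian nonparametrics perspective. \emph{J. Mach. Learn. Res.}, 23, 2022.
\bibitem{Singer} A. Singer. From graph to manifold Laplacian: the convergence rate. \emph{Appl. Comput. Harmon. Anal.}, 21, 2006.
\bibitem{Stone} C. Stone. Optimal global rates of convergence for nonparametric regression. \emph{Ann. Statist.}, 10, 1982.
\bibitem{Tropp} J. Tropp. Improved analysis of the subsampled randomized Hadamard transform. \emph{Adv. Adapt. Data Anal.}, 3, 2011.
\bibitem{WR} C. Wormell and S. Reich. Spectral convergence of diffusion maps: improved error bounds and an alternative normalization. \emph{SIAM J. Numer. Anal.}, 59, 2021.
\end{thebibliography}

\appendix

\section{Proofs of Lemmas \ref{lem:chart}, \ref{lem:cont} and \ref{lem:poly}}\label{app:local}

Write $g=g_x$, and let $\gamma=\sum_{2\le i<\alpha}\gamma_i$ be its Taylor polynomial at $0$, with $\gamma_i$ homogeneous of degree $i$. For $|u|<r_0$,
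\begin{equation}\label{eq:taylor}
|g|+|\gamma|\lesssim|u|^2,\quad|dg|+|d\gamma|\lesssim|u|,\quad|g-\gamma|\lesssim|u|^\alpha,\quad|dg-d\gamma|\lesssim|u|^{\alpha-1}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:chart}]
By orthogonality the kernel equals $k_0e^{-|v-w|^2/2}e^{-X}$, where $X=|g(hv)-g(hw)|^2/(2h^2)$. Let $Y$ be the same expression with $\gamma$ in place of $g$, and put $\varrho=1+|v|+|w|$. By \eqref{eq:taylor}, $|X-Y|\lesssim h^\alpha\varrho^{\alpha+2}$ and $Y\lesssim h^2\varrho^4$. Moreover $Y/h^2$ is a polynomial in $(v,w)$ with bounded degree and coefficients. Since $X,Y\ge0$, we have for $t=\lceil\alpha/2\rceil$
\[
\Big|e^{-X}-\sum_{i<t}\frac{(-Y)^i}{i!}\Big|\le|X-Y|+Y^t\lesssim h^\alpha\varrho^{4t}.
\]
The sum has the form $1+h^2R(v,w)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cont}]
Let $\norm f_{\CC^s}\le1$. Up to $O(h^\infty)$, the value $Kf(x)$ is the integral over $|v|<r_0/h$, against the standard Gaussian density, of
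\[
\Psi(h,v)=e^{-|g(hv)|^2/(2h^2)}\,\det\big(I+dg^Tdg\big)^{1/2}(hv)\;f(\Phi_x(hv)).
\]
By \eqref{eq:taylor}, replacing $g$ by $\gamma$ changes $h^{-2}|g(hv)|^2$ and $(dg^Tdg)(hv)$ by $O(h^\alpha(1+|v|)^{\alpha+2})$. After this replacement both are polynomials in $h$ divisible by $h^2$. Their coefficients of $h^i$ are bilinear in the pairs $(\gamma_a,\gamma_{a'})$ with $a+a'=i+2$, so they involve only $\gamma_2,\dots,\gamma_i$. Taylor's formula therefore gives
\[
\Psi(h,v)=\sum_{0\le i<s}h^i\Psi_i(v)+O\big(h^s(1+|v|)^C\big).
\]
Here $\Psi_i$ is a polynomial in $v$ with the parity of $i$. Its coefficients are polynomial in the derivatives of $g$, and linear in those of $f\circ\Phi_x$, all taken at $0$ and of order at most $i$. The odd terms integrate to zero. Let $A_jf(x)$ be the Gaussian integral of $\Psi_{2j}$ over $\RR^d$. This proves the expansion.

The first two factors of $\Psi$ have no term of order $h$. The metric in the chart is $I+O(|u|^2)$, so $\sum_i\partial_i^2(f\circ\Phi_x)(0)=-\Delta f(x)$. These two facts give the formula for $A_1$.

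It remains to check the regularity in $x$. Take a fixed $\CC^\alpha$ parametrization $\varphi$ and let $x=\varphi(\theta)$. Let $(e_l)$ be the Gram--Schmidt frame of $d\varphi(\theta)$. Then $\Phi_x=\varphi\circ\Theta^{-1}$, where $\Theta(\theta')=(e_l\cdot(\varphi(\theta')-\varphi(\theta)))_l$. By the chain rule, for $j\ge1$ the value $A_jf(x)$ is a linear combination of the derivatives of $f\circ\varphi$ at $\theta$ of order at most $2j$. The coefficients are smooth functions of the derivatives of $\varphi$ at $\theta$ of order at most $2j$, so they belong to $\CC^{\alpha-2j}$. Hence $A_j:\CC^s\to\CC^{s-2j}$ is bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
For $w\in Q$, apply Cauchy's estimates to $t\mapsto F(tw)$ on the circle $|t|=\sqrt m$. They give
\[
|F(w)-F_m(w)|\le\sum_{i>m}e^{dm}m^{-i/2}=O(h^\infty).
\]
The first inequality of part 2 is Markov's inequality, applied in each variable; see \cite{HST} for the case $r=1$.

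Next, $|v-\pi(v)|\lesssim\ell^{-3}$ for $v\in Q$. To see this, move $v$ to the nearest point $v'$ of $(1-\ell^{-3})Q$ and take a vertex within $\delta$ of $\Phi_x(hv')$. Its rescaled coordinate is within $\delta/h\le\ell^{-3}$ of $v'$, so it belongs to $V_x$. Taylor's formula for $p$ at $v$ now gives
\[
\norm{p-p\circ\pi}_{L^r(Q)}\le\sum_{a\ne0}\frac{(C\ell^{-3})^{|a|}}{a!}\norm{\partial^ap}_{L^r(Q)}\le(e^{C/\ell}-1)\norm p_{L^r(Q)}.\qedhere
\]
\end{proof}

\section{Analytical properties of the balanced graph}\label{app:graph}

In this section $q$ is balanced. Call a positive measure $\mu$ on $\MM$ \emph{regular} if, for some constant $a$,
\[
\mu(B(x,h))\lesssim h^d\quad\text{and}\quad\mu(B(x,ah))\gtrsim h^d\qquad\text{for all }x\in\MM .
\]
The volume measure is regular, and so is $\mu_N$ on the event \eqref{eq:good}. The measure $q$ is also regular. The upper bound is Step 1 of Section \ref{sec:pr:rigid}. The lower bound holds for large $a$, because \eqref{eq:onM} and \eqref{eq:tail} give $\frac12\le Kq(x)\le k_0q(B(x,ah))+Ce^{-a^2/4}$. Note also that $\nu_x\asymp q_x$.

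It is convenient to use the untruncated operator $\tilde Pf=K(fq)/Kq$. It satisfies
\begin{equation}\label{eq:trunc}
\norm{Pf-\tilde Pf}_\infty=O(h^\infty)\norm f_{L^1(\nu)} .
\end{equation}
Put $v_f=\tilde P(f^2)-(\tilde Pf)^2$ and $\EE_1(f)=\EE(f)+\norm f_\nu^2$.

\begin{lemma}\label{lem:var}
For every regular measure $\mu$ and every $f\in\RR^V$,
\[
\int\tilde P|f|\,d\mu\asymp\int|f|\,d\nu,\qquad\int v_f\,d\mu\lesssim h^2\EE_1(f),\qquad\int_\MM|\nabla\tilde Pf|^2\lesssim\EE_1(f).
\]
Moreover, for every Lipschitz function $g$ on $\MM$,
\begin{equation}\label{eq:compare}
\norm{f-g}_\nu^2\lesssim\norm{\tilde Pf-g}_{L^2(\MM)}^2+h^2\EE_1(f)+h^2\operatorname{Lip}(g)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first relation follows from Fubini's theorem, since $K\mu\asymp1$ and $Kq\asymp1$. For the second, write
\[
\int v_f\,d\mu\asymp\sum_{y,z}q_yq_z(f(y)-f(z))^2\int k(x,y)k(x,z)\mu(dx).
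\]
With $\zeta=(y+z)/2$ we have $k(x,y)k(x,z)=k_0^2e^{-|y-z|^2/(4h^2)}e^{-|x-\zeta|^2/h^2}$. So the pairs with $|y-z|>h\ell$ contribute $O(h^\infty)\norm f_\nu^2$. For the other pairs, $\zeta$ is within $Ch^2\ell^2\le h$ of $\MM$, and the last factor has integral $\asymp h^d$ against any regular measure. We may therefore replace $\mu$ by $q$ at the cost of a constant. We may then replace $k$ by $\bar k$ at the cost of $O(h^\infty)\norm f_\nu^2$. Finally, $(f(y)-f(z))^2\le2(f(y)-f(x))^2+2(f(z)-f(x))^2$, so the resulting sum is at most $Ch^2\EE(f)$.

For the third relation, let $Y$ have law proportional to $k(x,\cdot)q$. The ambient gradient of $\tilde Pf$ at $x$ is $h^{-2}\operatorname{Cov}(f(Y),Y)$. By \eqref{eq:tail}, $\mathbb E|Y-x|^2\lesssim h^2$. Hence $|\nabla\tilde Pf|^2\lesssim h^{-2}v_f$, and the second relation applies.

With the same $Y$,
\[
\mathbb E\big(f(Y)-g(Y)\big)^2\lesssim v_f(x)+\big(\tilde Pf(x)-g(x)\big)^2+h^2\operatorname{Lip}(g)^2 .
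\]
Integrating over $x$ and using the first two relations proves \eqref{eq:compare}.
\end{proof}

\begin{lemma}\label{lem:ultra}
For all integers $t\ge2$ and all $f\in\RR^V$, we have $\norm{P^tf}_\infty^2\lesssim\big(1+(th^2)^{-d/2}\big)\norm f_\nu^2$.
\end{lemma}

\begin{proof}
We use Nash's method \cite{SC}. On $\MM$, Nash's inequality states that $\norm g_{L^2}^2\lesssim r^2\norm{\nabla g}_{L^2}^2+r^{-d}\norm g_{L^1}^2$ for $0<r\le1$. Apply it to $\tilde Pf$ and use Lemma \ref{lem:var}, including \eqref{eq:compare} with $g=0$. For small $r$ the term $r^2\norm f_\nu^2$ can be absorbed on the left. Thus, for some constants $r_1$ and $C_1$,
\begin{equation}\label{eq:nash}
\norm f_\nu^2\le C_1r^2\EE(f)+C_1r^{-d}\norm f_{L^1(\nu)}^2,\qquad h\le r\le r_1 .
\end{equation}
Since $k$ is positive semidefinite, $P\ge-O(h^\infty)\ge-\frac12$ on $L^2(\nu)$. Hence $\norm f_\nu^2-\norm{Pf}_\nu^2\ge h^2\EE(f)/4$.

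Let $\norm f_{L^1(\nu)}=1$ and $a_t=\norm{P^tf}_\nu^2$. This sequence is nonincreasing, and $a_1\le\norm{Pf}_\infty\le2C_1h^{-d}$ after enlarging $C_1$. As long as $a_t\ge2C_1r_1^{-d}$, we may apply \eqref{eq:nash} to $P^tf$ with $r=(2C_1/a_t)^{1/d}$. This gives $a_t-a_{t+1}\gtrsim h^2a_t^{1+2/d}$, and so $a_{t+1}^{-2/d}\ge a_t^{-2/d}+ch^2$. It follows that $a_t\lesssim1+(th^2)^{-d/2}$ for all $t\ge1$. Duality gives the claimed bound on $V$. It extends to $\MM$ because $\norm{P^tf}_\infty\le\max_V|P^{t-1}f|$.
\end{proof}

\begin{lemma}\label{lem:eig}
For each fixed $j$, we have $\hat\lambda_j\to\lambda_j$ as $h\to0$, uniformly in $V$ and $q$.
\end{lemma}

\begin{proof}
For fixed indices, $\inner{\phi_a|\phi_{a'}}_\nu\to\mathbf 1_{a=a'}$ by \eqref{eq:quad}, and $\norm{\LL\phi_a-\lambda_a\phi_a}_\infty\to0$ by Theorem \ref{thm:rigid}. The min-max principle gives $\hat\lambda_j\le\lambda_j+o(1)$.

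Conversely, take a unit vector $f\in\Sigma^j$ that is orthogonal in $L^2(\nu)$ to $\phi_1,\dots,\phi_{j-1}$. Then $\EE(f)\le\hat\lambda_j\lesssim1$. Fix $t\ge j$ and let $\mathcal S=\mathrm{span}(\phi_1,\dots,\phi_t)$. The $L^2(\MM)$ projection of $\tilde Pf$ on $\mathcal S$ is at squared distance at most $C/\lambda_{t+1}$ from $\tilde Pf$, and its Lipschitz constant is bounded in terms of $t$. So by \eqref{eq:compare} the $L^2(\nu)$ projection $g$ of $f$ on $\mathcal S$ satisfies
\[
\norm{f-g}_\nu^2\le C/\lambda_{t+1}+o(1),
\]
where $C$ does not depend on $t$.

Now $\LL g=\Delta g+o(1)$, and $\Delta g\in\mathcal S$ is orthogonal to $f-g$ in $L^2(\nu)$. Also $g$ is orthogonal in $L^2(\nu)$ to $\phi_1,\dots,\phi_{j-1}$. Therefore
\[
\hat\lambda_j\ge\EE(f)\ge\EE(g)+2\inner{\LL g|f-g}_\nu\ge\lambda_j\norm g_\nu^2-o(1)\ge\lambda_j(1-C/\lambda_{t+1})-o(1).
\]
Let $h\to0$ and then $t\to\infty$.
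\end{proof}

\begin{lemma}\label{lem:basis}
Let $J_*=\lfloor c_*(h\ell)^{-d}\rfloor$, where $c_*$ is a small constant, and let $\mu$ be regular. The following hold for $1\le J\le J_*$.
\begin{enumerate}
\item $1+\hat\lambda_J\asymp J^{2/d}$, and in particular $J_*\le J_{\max}$.
\item For $g\in\Sigma^J$, we have $\norm g_\infty^2\lesssim J\norm g_\nu^2$ and $\norm g_{L^2(\mu)}\asymp\norm g_\nu$.
\item If $0<\beta\le\alpha$ and $\norm f_{\CC^\beta}\le1$, there are numbers $(\theta_j)_{j\le J_*}$, not depending on $J$ or $\mu$, such that
\[
|\theta_1|\lesssim1,\qquad\sum_{J<j\le J_*}\theta_j^2\lesssim J^{-2\beta/d},\qquad\Big\|f-\sum_{j\le J}\theta_ju_j\Big\|_{L^2(\mu)}\lesssim J^{-\beta/d}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Parts 1 and 2.} For $r=cJ^{-1/d}$ with $c$ small, there are $J$ points $z_i\in\MM$ at mutual distance at least $4r$. Choose $c_*$ so that $r\ge h\ell$. The functions $\chi_i=(1-|\cdot-z_i|/r)_+$ have disjoint supports, and no edge joins two of these supports. By the regularity of $q$, we have $\norm{\chi_i}_\nu^2\gtrsim r^d$ and $\EE(\chi_i)\lesssim r^{d-2}$. The min-max principle gives $\hat\lambda_J\lesssim J^{2/d}$. In particular $\Lambda:=1+\hat\lambda_J\lesssim(h\ell)^{-2}$.

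Let $t=1+\lceil1/(\Lambda h^2)\rceil$. Any $g\in\Sigma^J$ can be written as $g=P^tg'$ with $\norm{g'}_\nu\lesssim\norm g_\nu$. By Lemma \ref{lem:ultra}, $\norm g_\infty^2\lesssim\Lambda^{d/2}\norm g_\nu^2$. Equivalently, $\sum_{j\le J}u_j^2\lesssim\Lambda^{d/2}$ on $\MM$. Integrating against $\nu$ gives $J\lesssim\Lambda^{d/2}$. This proves part 1 and the first bound of part 2.

Next write $g=Pg'$, with $g'\in\Sigma^J$ and $\norm{g'}_\nu\asymp\norm g_\nu$. We have
\[
\norm{\tilde Pg'}_{L^2(\mu)}^2=\int\tilde P(g'^2)\,d\mu-\int v_{g'}\,d\mu .
\]
By Lemma \ref{lem:var}, the first integral is $\asymp\norm{g'}_\nu^2$ and the second is $O(\ell^{-2})\norm{g'}_\nu^2$. Together with \eqref{eq:trunc}, this completes part 2.

\emph{Part 3.} Let $p_J$ be the $L^2(\nu)$ projection on $\Sigma^J$. We first prove
\begin{equation}\label{eq:jackson}
\norm{f-p_Jf}_\nu\lesssim J^{-\beta/d}\norm f_{\CC^\beta},\qquad0<\beta\le\alpha,
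\end{equation}
by an induction on the smoothness similar to that in \cite{RR}. Put $r=J^{-1/d}$, so that $h\lesssim r$. By part 1,
\begin{equation}\label{eq:step}
\norm{(I-p_J)f}_\nu\lesssim r^2\norm{(I-p_J)(f+\LL f)}_\nu .
\end{equation}
Let $\norm f_{\CC^\beta}\le1$. If $\beta\le2$, mollification in charts gives a function $f_r$ with $\norm{f-f_r}_\infty\lesssim r^\beta$ and $\norm{f_r}_{\CC^2}\lesssim r^{\beta-2}$. By Theorem \ref{thm:rigid}, $\norm{\LL f_r}_\infty\lesssim r^{\beta-2}$. Applying \eqref{eq:step} to $f_r$ proves \eqref{eq:jackson} in this case.

If $\beta>2$, Theorem \ref{thm:rigid} gives $\LL f=-2\sum_{0<2j<\beta}h^{2j-2}B_jf+O(h^{\beta-2})$. Apply the induction hypothesis to $f\in\CC^{\beta-2}$ and to each $B_jf\in\CC^{\beta-2j}$. The right side of \eqref{eq:step} is then at most a constant times
\[
r^2\Big(r^{\beta-2}+\sum_{0<2j<\beta}h^{2j-2}r^{\beta-2j}+h^{\beta-2}\Big)\lesssim r^\beta .
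\]
This proves \eqref{eq:jackson}.

Now apply \eqref{eq:invert} with $\mathcal T=P$, as Theorem \ref{thm:rigid} allows. Then $Pf^\sharp=f+O(h^\beta)$. Applying \eqref{eq:jackson} to each $f^{[j]}$ gives $\norm{f^\sharp-p_Jf^\sharp}_\nu\lesssim r^\beta$. Set $\theta_j=(1-h^2\hat\lambda_j/2)\inner{f^\sharp|u_j}_\nu$. The bounds on the coefficients follow. Moreover, on $\MM$,
\[
f-\sum_{j\le J}\theta_ju_j=P(f^\sharp-p_Jf^\sharp)+O(h^\beta).
\]
Finally, $P$ is bounded from $L^2(\nu)$ to $L^2(\mu)$, by Jensen's inequality, Lemma \ref{lem:var} and \eqref{eq:trunc}.
\end{proof}

\section{Proof of Theorem \ref{thm:post}}\label{app:post}

Let $\varepsilon_n=n^{-\beta/(2\beta+d)}$ and $J_n=\lceil n\varepsilon_n^2\rceil$, so that $J_n^{-\beta/d}\asymp\varepsilon_n$. Let $A$ be an integer constant, to be chosen in Step 3. We condition on the unordered set $V$ and assume \eqref{eq:good}. Then $J_*\gtrsim N/\ln^{7d}N$. Since $N\ge n$, we have $AJ_n\le J_*$ for large $n$.

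Take the coefficients $\theta_j$ of $f_0$ from Lemma \ref{lem:basis}, and let $g_n=\sum_{j\le J_n}\theta_ju_j$. Then
\begin{equation}\label{eq:gn}
\norm{f_0-g_n}_N+\norm{f_0-g_n}_{L^2(\MM)}\lesssim\varepsilon_n .
\end{equation}

\emph{Step 1: the labelled points.} Given $V$, they form a uniform sample of size $n$ without replacement. Split $g_n$ into dyadic blocks of indices. By Lemma \ref{lem:basis},
\[
\norm{g_n}_\infty\lesssim\sum_{1\le2^i\le2J_n}2^{i(1/2-\beta/d)}=o(\sqrt{J_n}).
\]
The variable $\norm{f_0-g_n}_n^2$ has mean $\norm{f_0-g_n}_N^2$. Its variance is at most $\norm{f_0-g_n}_\infty^2\norm{f_0-g_n}_N^2/n=o(\varepsilon_n^4)$.

We also use the matrix Chernoff inequality without replacement \cite[Theorem 2.2]{Tropp}, in the following form. Suppose a finite family of positive semidefinite $J\times J$ matrices has average $I$ and norms at most $B$. Then the average of a sample of size $n$ has its spectrum in $[\frac12,\frac32]$ with probability at least $1-2Je^{-cn/B}$. Apply this to the matrices $e(x)e(x)^T$, $x\in V$, where $e$ is an $L^2(\mu_N)$-orthonormal basis of $\Sigma^{AJ_n}$. By Lemma \ref{lem:basis} we may take $B\lesssim AJ_n$.

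Hence, with probability tending to $1$,
\begin{equation}\label{eq:design}
\norm{f_0-g_n}_n\lesssim\varepsilon_n,\qquad\norm g_n\asymp\norm g_N\asymp\norm g_\nu\asymp\norm g_{L^2(\MM)}\quad(g\in\Sigma^{AJ_n}).
\end{equation}
The constants do not depend on $A$. From now on we condition on covariates that satisfy \eqref{eq:design}.

\emph{Step 2: prior mass.} The event $\{J=J_n,\ |\tau-\beta/d|\le1/\ln J_n\}$ has prior probability at least $e^{-CJ_n}$. On this event the scales $s_j=j^{-1/2-\tau}$ satisfy $s_j\asymp j^{-1/2-\beta/d}$ for $j\le J_n$. Summing over dyadic blocks gives $\sum_{j\le J_n}\theta_j^2/s_j^2\lesssim J_n$. Let $t_j=(j/J_n)^{1/2+\beta/d}\le1$. Then
\[
\mathbb P\big(|Z_j-\theta_j/s_j|\le t_j\text{ for all }j\le J_n\big)\ge\prod_{j\le J_n}ct_je^{-\theta_j^2/s_j^2}\ge e^{-CJ_n},
\]
where we used $J!\ge(J/e)^J$. When these inequalities hold, $\norm{f-g_n}_\nu^2\le\sum_js_j^2t_j^2\lesssim\varepsilon_n^2$. By \eqref{eq:design} there are constants $C_1,C_2$, independent of $A$, such that
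\[
\Pi(\mathcal B)\ge e^{-C_2J_n},\qquad\mathcal B=\{\norm{f-f_0}_n\le C_1\varepsilon_n\}.
\]

\emph{Step 3: the likelihood.} The log-likelihood ratio is
\[
l(f)=\sigma^{-2}\Big(\sum_{i\le n}\xi_i(f-f_0)(x_i)-\frac n2\norm{f-f_0}_n^2\Big).
\]
Its average under $\Pi(\cdot\,|\,\mathcal B)$ is Gaussian, with mean at least $-CJ_n$ and variance at most $CJ_n$. By Jensen's inequality, with probability tending to $1$,
\[
\int e^{l}\,d\Pi\ge e^{-C_3J_n},
\]
where $C_3$ does not depend on $A$. Choose $A$ with $A\ln2>C_3+1$. Since $\mathbb E\int_{\{J>AJ_n\}}e^l\,d\Pi\le2^{1-AJ_n}$, the posterior mass of $\{J>AJ_n\}$ tends to $0$ in probability.

For $f\in\Sigma^{AJ_n}$, the vectors $((f-f_0)(x_i))_{i\le n}$ lie in a fixed subspace of $\RR^n$ of dimension at most $AJ_n+1$. With probability tending to $1$, the projection of the noise on this subspace has norm at most $C_4\sqrt n\,\varepsilon_n$. If $f\in\Sigma^{AJ_n}$ and $\norm{f-f_0}_n>C_5\varepsilon_n$ with $C_5\ge4C_4$, it follows that
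\[
l(f)\le-C_5^2n\varepsilon_n^2/(4\sigma^2).
\]
For $C_5$ large, the posterior therefore concentrates on $\{f\in\Sigma^{AJ_n}:\norm{f-f_0}_n\le C_5\varepsilon_n\}$.

\emph{Step 4: the other norms.} For $f$ in this set, $f-g_n\in\Sigma^{AJ_n}$ and $\norm{f-g_n}_n\lesssim\varepsilon_n$. By \eqref{eq:design} the same bound holds in $\norm\cdot_N$ and in $L^2(\MM)$. Together with \eqref{eq:gn}, this proves the theorem. \qed

\end{document}
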